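\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lemma}[teor]{Lemma}
\newtheorem{claim}{Claim}[section]
\newtheorem*{ct}{Convergence Theorem}
\newtheorem*{prt}{Petersen--Roesch Theorem}
\newtheorem*{dht}{Straightening in Families}
\newtheorem*{notation}{Notation}
\theoremstyle{definition}
\newtheorem{defi}[teor]{Definition}

\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\S{\mathbb{S}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\title{Parabolic limits of Mandelbrot sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $|\lambda|<1$ the connectedness locus $M_\lambda$ of the family $Per_1(\lambda)$ of quadratic rational maps is a copy of the Mandelbrot set $M$, and it moves holomorphically with $\lambda$. We study this motion at the boundary point $\lambda=1$, where the external class becomes parabolic. We prove that it converges uniformly on $M$ if and only if
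$$\Re\frac{1}{1-\lambda}\rightarrow+\infty,$$
and that the limit is the Petersen--Roesch homeomorphism onto the parabolic Mandelbrot set $M_1$. The same condition characterizes the Hausdorff convergence of $M_\lambda$ to $M_1$. As a consequence, $M$ and $M_1$ are ambient isotopic.
\end{abstract}

\section{Introduction}

The family $Per_1(\lambda)$ consists of the conjugacy classes of quadratic rational maps with a fixed point of multiplier $\lambda$. It is a complex line, and we call $M_\lambda$ its connectedness locus (see \cite{M1}). When $|\lambda|<1$, a map in $M_\lambda$ is described by two independent data. Its \textit{internal class} is the hybrid class of a polynomial $Q_c(z)=z^2+c$, with $c$ in the Mandelbrot set $M$. Its \textit{external class} is a Blaschke product which depends only on $\lambda$. Fixing the first and varying the second, one obtains homeomorphisms $\Phi^\lambda:M\rightarrow M_\lambda$, which form a holomorphic motion over the unit disc.

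At $\lambda=1$ the maps are no longer quadratic-like. Lomonaco \cite{L} showed that they still split into an internal and an external class, provided that the external map is allowed a parabolic fixed point, and that this external map is $h(z)=\frac{3z^2+1}{3+z^2}$. Milnor \cite{M1} conjectured that $M_1$ is homeomorphic to $M$, and Petersen and Roesch \cite{PR} constructed a dynamical homeomorphism $\Phi^1:M\rightarrow M_1$. They point out (\cite{PR}, Section 2) that the conjecture is suggested by the apparent convergence of $M_\lambda$ to $M_1$, but that no available theory extends the motion to $\lambda=1$. Their proof compares $M$ with $M_1$ directly, and leaves the convergence open. Since $\Phi^1$ has no quasiconformal extension near any point of $\partial M$, compactness of quasiconformal maps cannot decide it.

The purpose of this paper is to settle this question. An example shows what the answer has to be. If $Q_c$ has a fixed point of multiplier $\mu$, with $|\mu|\leq1$, then $\Phi^\lambda(c)$ has fixed points of multipliers $\lambda$, $\mu$ and
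$$\nu=\frac{2-\lambda-\mu}{1-\lambda\mu}.$$
For each $\mu$, the number $\nu$ tends to $1$ with $\lambda$. However, if $\lambda$ tends to $1$ along a circle tangent to the unit circle, we can choose $\mu$ so that $\nu$ stays away from $1$. The convergence is uniform on the main cardioid exactly when $\lambda$ enters every horodisc at $1$. We will prove that the rest of the Mandelbrot set imposes no further condition.

Limits of this kind have been studied for one map at a time. The condition on $\lambda$ is McMullen's horocyclic convergence, introduced in \cite{Mc} for geometrically finite maps. Pinching deformations were shown to converge by Cui and Tan \cite{CT} for geometrically finite maps, and by Ha\"issinsky and Tan \cite{HT} for weakly hyperbolic ones. Ha\"issinsky's surgery \cite{Ha} produces the parabolic map when the critical orbit stays away from the $\beta$-fixed point. Our result needs no hypothesis on the critical orbit, and it is uniform in $c$. We use the theorem of \cite{PR}, and we do not assume that $M$ is locally connected.

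Following the point of view of \cite{L}, we will first show that the external classes converge to $h$, and that this forces every limit map into $M_1$. Then we will construct curves which persist under the perturbation, and which divide a small Julia set from the rest of the dynamics. Finally, we will prove that the internal class cannot drift while the external class becomes parabolic.

\section{Preliminaries}\label{pre}

For $\lambda\neq0$, every member of $Per_1(\lambda)$ is represented by a map
$$f_{\lambda,A}(z)=\frac1\lambda\Big(z+A+\frac1z\Big),$$
where $A$ is unique up to sign. The fixed point $\infty$ has multiplier $\lambda$, and the critical points are $\pm1$. We identify $Per_1(\lambda)$ with $\C$ by the product of the other two fixed point multipliers, which is
\begin{equation}\label{sigma}
\sigma(f_{\lambda,A})=\frac{(2-\lambda)^2-A^2}{\lambda^2}.
\end{equation}
For $|\lambda|<1$ or $\lambda=1$, let $\Lambda_f$ be the basin of $\infty$ (for $f_{1,0}$ we take the right half-plane), and set $K_f=\widehat\C\setminus\Lambda_f$. The map $f$ belongs to $M_\lambda$ if and only if $\Lambda_f$ contains exactly one critical point, and then $\Lambda_f$ is simply connected (see \cite{M1}).

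For $\lambda\in\D$ and $c\in M$, the map $\Phi^\lambda(c)$ is the unique $f\in M_\lambda$ whose quadratic-like restriction around $K_f$ is hybrid equivalent to $Q_c$. The maps $\Phi^\lambda:M\rightarrow M_\lambda$ are homeomorphisms, holomorphic in the interior of $M$. They form a holomorphic motion, and $\Phi^0(c)=4c$ (see \cite{DH}, \cite{BB} and \cite{PR}, Section 2).

\begin{prt}
There is a homeomorphism $\Phi^1:M\rightarrow M_1$, holomorphic in the interior of $M$, with the following property. For $c\in M$ and $g=\Phi^1(c)$, there is an orientation preserving homeomorphism $\rho$ of the sphere which maps the filled Julia set $K_c$ onto $K_g$, conjugates $Q_c$ to $g$ on $K_c$, and is conformal in the interior of $K_c$.
\end{prt}

This is Theorem A of \cite{PR}. Holomorphy in the interior comes from the construction of $\Phi^1$, which preserves the multiplier of a non-repelling fixed point and the hybrid class of a renormalization (see \cite{PR1} and \cite{PR}).\\

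We need three facts about quadratic polynomials. A \textit{center} is a parameter for which the critical point is periodic. Centers of arbitrarily high period accumulate at every point of $\partial M$. We denote by $\beta$ the landing point of the ray of angle $0$, at which no other ray lands.

\begin{enumerate}
\item[(Q1)] A \textit{wake} is the open region cut off from $0$ by the two periodic parameter rays, of angles $\theta_\pm\neq0$, which land at a root other than $1/4$. If $c\in M$ and $Q_c$ has no parabolic cycle, then $c$ lies in the wake if and only if the dynamical rays $\theta_\pm$ land together. Given two distinct centers, some wake contains exactly one of them (see \cite{M2}).

\item[(Q2)] Let $c\neq c'$ be parameters in $M$ for which all cycles in $\C$ are repelling. If $c$ is not infinitely renormalizable, some wake contains exactly one of them. The closure of a non-hyperbolic component of the interior of $M$ consists of infinitely renormalizable parameters. This is Yoccoz's Theorem (see \cite{Hu} and \cite{S}).

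\item[(Q3)] Let $c$ be infinitely renormalizable. Then all cycles in $\C$ are repelling, $K_c$ has empty interior, and the critical orbit is infinite. There is a simple renormalization whose filled Julia set $K'\ni0$ contains no fixed point of $Q_c$. Any two points $x\in K'$ and $x'\in K_c\setminus K'$ are separated by two rational rays with a common landing point, different from $x$ and $x'$.
\end{enumerate}

For the last statement, recall that $K'$ is cut out of $K_c$ by rays landing at its own $\beta$-fixed point and at the iterated preimages of this point in $K'$ (see \cite{M2}). Thus a pair of rays landing at a preperiodic point $w\in K'$ separates $x'$ from $K'\setminus\{w\}$. If $x=w$, we use Kiwi's theorem \cite{K}: when all cycles are repelling, a preperiodic point is separated from any other point of $K_c$ by a pair of rational rays.

Let $b_c$ be the B\"ottcher coordinate of $Q_c$. The map $c\mapsto b_c(c)$ is an isomorphism from $\C\setminus M$ to $\C\setminus\overline\D$. The next statement is proved in \cite{DH}, Chapter II.

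\begin{dht}
Let $F_w:U'_w\rightarrow U$ be an analytic family of quadratic-like maps with smooth boundaries. On a small neighbourhood of any given parameter there exist:
\begin{itemize}
\item homeomorphisms $T_w:\overline U\setminus U'_w\rightarrow\{R\leq|z|\leq R^2\}$, where $R>1$, jointly continuous in the point and in $w$, with $T_w\circ F_w=T_w^2$ on $\partial U'_w$;
\item a continuous function $\chi$, and hybrid conjugacies $\varphi_w$ from $F_w$ to $Q_{\chi(w)}$, with $b_{\chi(w)}\circ\varphi_w=T_w$ on $\overline U\setminus U'_w$.
\end{itemize}
For every $c\in M$, the set $\chi^{-1}(c)$ is complex analytic.
\end{dht}

For Fatou coordinates, the Snail Lemma and the holomorphic index we refer to \cite{M3}. For prime ends and the theorems of Lindel\"of and Wolff we refer to \cite{Po}.

\begin{notation}
We write $\E=\widehat\C\setminus\overline\D$, and
$$r(\lambda)=\Re\frac1{1-\lambda}\in\Big(\frac12,\infty\Big)\ \mbox{ for }\lambda\in\D,\qquad r(1)=\infty.$$
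\end{notation}

\section{Definitions and statement of\\ the Convergence Theorem}\label{de}

\begin{defi}\textbf{(Marked maps)\ }
A \textit{marked map} is a map $f=f_{\lambda,A}$, with $0<|\lambda|<1$ or $\lambda=1$, such that $1\in\Lambda_f$ and $-1\in K_f$.
\end{defi}

For these values of $\lambda$, each point of $M_\lambda$ is represented by exactly one marked map, and we do not distinguish between the two.

\begin{defi}\textbf{(Horocyclic convergence)\ }
A sequence $\lambda_n\in\D\cup\{1\}$ tends to $1$ \textit{horocyclically} if $r(\lambda_n)\rightarrow\infty$. Marked maps $f_n\in M_{\lambda_n}$ tend \textit{horocyclically} to $g\in M_1$ if in addition $\sigma(f_n)\rightarrow\sigma(g)$. A property holds for $f$ \textit{horocyclically close} to $g$ if, for some $\epsilon>0$, it holds for all marked maps $f\in M_\lambda$ with $r(\lambda)>1/\epsilon$ and $|\sigma(f)-\sigma(g)|<\epsilon$.
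\end{defi}

The sets $\{r(\lambda)>r_0\}$ are the horodiscs at $1$. Hence every non-tangential approach to $1$ is horocyclic, and so are some tangential ones.

\subsubsection*{Examples}
\begin{enumerate}
\item Let $c=-1$. The critical point $-1$ of $f_{\lambda,A}$ has period $2$ when $A=\frac{2+\lambda}{1+\lambda}$. Hence
$$\Phi^\lambda(-1)=\frac{\lambda^2-2\lambda-4}{(1+\lambda)^2},$$
which tends to $-5/4$ as $\lambda\rightarrow1$. The pole at $\lambda=-1$ illustrates the divergence of limbs at the other roots of unity (see \cite{P}). We do not treat those boundary points here.

\item Let $c(\mu)=\mu/2-\mu^2/4$ with $|\mu|\leq1$. The map $\Phi^\lambda(c(\mu))$ has a second fixed point of multiplier $\mu$: this is clear for $|\mu|<1$, and follows by continuity for $|\mu|=1$. Thus $\Phi^1(c(\mu))=\mu$, and for $\lambda\in\D$ and $\mu\neq1$ the index formula gives
\begin{equation}\label{card}
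\Phi^\lambda(c(\mu))=\mu\Big(1+\frac1{s+s'-1}\Big),\qquad s=\frac1{1-\lambda},\quad s'=\frac1{1-\mu}.
\end{equation}
As $s'$ ranges over the half-plane $\Re s'\geq1/2$, the maximum of $|\Phi^\lambda-\Phi^1|$ over these parameters is exactly $1/(r(\lambda)-\frac12)$.
\end{enumerate}

\subsubsection*{Statement of the main result}

\begin{ct}
\
\begin{enumerate}
\item If $\lambda_n\rightarrow1$ horocyclically, then $\Phi^{\lambda_n}\rightarrow\Phi^1$ uniformly on $M$. In particular $M_{\lambda_n}\rightarrow M_1$ in the Hausdorff topology.
\item If $\lambda_n\in\D$ tends to $1$, but not horocyclically, then $M_{\lambda_n}$ does not converge to $M_1$.
\item The maps $\Phi^t$, $0\leq t\leq1$, extend to an isotopy of the plane. In particular $\Phi^1$ extends to a homeomorphism of $\C$.
\end{enumerate}
\end{ct}

Part 1 is Theorem \ref{thm}, part 2 is Proposition \ref{sharp}, and part 3 is Proposition \ref{iso}.

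\section{The external class of a limit map}

Let $f\in M_\lambda$ be a marked map, and let $\psi_f:\E\rightarrow\Lambda_f$ be a Riemann map with $\psi_f(\infty)=1$. Then $B_f=\psi_f^{-1}\circ f\circ\psi_f$ is a Blaschke product of degree $2$, the \textit{external map} of $f$. It has a single fixed point on $\S^1$, and we normalize $\psi_f$ by placing this point at $1$. If $\lambda=1$, then $B_f=h$ (see \cite{L}, Section 4).

\begin{lemma}\label{bl}
If $f_n\in M_{\lambda_n}$ and $\lambda_n\rightarrow1$ horocyclically, then $B_{f_n}\rightarrow h$.
\end{lemma}
\begin{proof}
The map $B_f$ is $z^2$ followed by an automorphism of $\E$ fixing $1$. In the coordinate $w=\frac{z+1}{z-1}$ it therefore reads $a(w+1/w)+ib$, with $a>0$ and $b\in\R$, while $h$ reads $w+1/w$. For $|\lambda|<1$ its fixed points have multipliers $1/a$, $\lambda$ and $\overline\lambda$. The index formula and (\ref{sigma}) give
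$$\frac1{1-a}=2r(\lambda),\qquad(2a-1)^2+b^2=|\lambda|^2.$$
Hence $a\rightarrow1$ and $b\rightarrow0$ when $r(\lambda)\rightarrow\infty$.
\end{proof}

The use of normalized Riemann maps in the next proof is borrowed from the compactness lemma in \cite{BLLM}, Section 2.

\begin{prop}\label{comp}
Let $f_n\in M_{\lambda_n}$ be marked maps, where $\lambda_n\rightarrow1$ horocyclically. Along a subsequence, $f_n$ converges uniformly on the sphere to a marked map $g\in M_1$, and $\psi_{f_n}\rightarrow\psi_g$ locally uniformly on $\E$.
\end{prop}
\begin{proof}
Choose M\"obius maps $m_n$ with $m_n\circ\psi_{f_n}(z)=z+O(1/z)$. Along a subsequence these maps converge to a univalent map. By Lemma \ref{bl}, on the image of the latter the maps $m_n\circ f_n\circ m_n^{-1}$ converge to a map of degree $2$. So they do not degenerate, and they converge on the sphere to a quadratic rational map. Along a further subsequence, the points $m_n(1)$, $m_n(-1)$ and $m_n(\infty)$ converge to its two critical points and to a fixed point of multiplier $1$. These three points are distinct, hence $m_n$ converges to a M\"obius map.

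Therefore $f_n\rightarrow g=f_{1,A}$ and $\psi_{f_n}\rightarrow\psi$, where $\psi$ is univalent, $\psi(\infty)=1$ and $g\circ\psi=\psi\circ h$. It remains to prove that $V=\psi(\E)$ equals $\Lambda_g$. Indeed $V$ contains only one critical point, so this will show that $g$ is a marked map and that $\psi=\psi_g$.

The domain $V$ is completely invariant, because $g:V\rightarrow V$ has degree $2$. By Montel's Theorem it lies in a Fatou component $\Omega\subset\C$, which must be an attracting or a parabolic basin. Set $z_k=g^k(1)$. The orbit of $1$ under $w+1/w$ is real and tends to infinity, so the hyperbolic distance in $V$ between $z_k$ and $z_{k+1}$ tends to $0$. By the Koebe Theorem,
\begin{equation}\label{step}
\frac{|z_{k+1}-z_k|}{\operatorname{dist}(z_k,\partial V)}\rightarrow0.
\end{equation}
Suppose that $z_k$ tends to an attracting fixed point $z_*$. Then $z_*\notin V$, as $h$ has no fixed point in $\E$, and $|z_k-z_*|=O(|z_{k+1}-z_k|)$. This contradicts (\ref{step}). Thus $\Omega$ is the basin of a fixed point of multiplier $1$, which can only be $\infty$, and $\Omega=\Lambda_g$.

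Let $x\in\Omega$. In an attracting Fatou coordinate the difference between $g^k(x)$ and $z_k$ is constant. By Koebe distortion, $|g^k(x)-z_k|=O(|z_{k+1}-z_k|)$. By (\ref{step}), $g^k(x)\in V$ for large $k$, and so $x\in V$.
\end{proof}

In particular, if $f_n\rightarrow g$ horocyclically, the whole sequences $f_n$ and $\psi_{f_n}$ converge to $g$ and $\psi_g$. We will often use the following consequence:
\begin{equation}\label{usc}
\begin{array}{c}
\mbox{any compact subset of $\Lambda_g$ is contained in $\Lambda_f$}\\
\mbox{for $f$ horocyclically close to $g$.}
\end{array}
\end{equation}

\subsection{The external class of a small Julia set}

The external map of $K_g$ is parabolic. We now check that the external map of a small Julia set inside $K_g$ is not. A similar argument for polynomials appears in \cite{BOPT}.

\begin{prop}\label{ql}
Let $c$ be infinitely renormalizable, let $K'$ be as in (Q3), and let $p$ be its period. Then the iterate $g^p$ of $g=\Phi^1(c)$ has a quadratic-like restriction $F:U'\rightarrow U$, with smooth boundaries and $\overline U\subset\C$, whose filled Julia set is $L=\rho(K')$ and whose critical point is $-1$.
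\end{prop}
\begin{proof}
The set $L$ is a full continuum. It contains no fixed point of $g$, so $\infty\notin L$. It contains $\rho(0)=-1$, the only point of $K_g$ whose image has a single preimage. Moreover $L$ is an isolated component of $g^{-p}(L)$, and it is mapped onto itself with degree $2$, because the same holds for $K'$. Hence $g^p$ restricts to a double covering between two thin annuli with inner boundary $\partial L$. Conjugating by a Riemann map of $\widehat\C\setminus L$ and reflecting, we obtain a real-analytic double covering $e:\S^1\rightarrow\S^1$ without critical points.

Suppose that $e$ has a non-repelling cycle. It is attracting or parabolic, so there is an open subset of $\E$ whose orbits remain as close to $\S^1$ as we wish. This gives an open set whose orbits under $g^p$ remain near $L$. But $\Lambda_g$ is dense by (Q3), and its orbits tend to $\infty$. Thus all cycles of $e$ are repelling.

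By Ma\~n\'e's Theorem \cite{Ma}, a $C^2$ double covering of the circle with no critical points and only repelling cycles is expanding. So $\S^1$ has a thin smooth annular neighbourhood which compactly contains its preimage under $e$, and from which all points off $\S^1$ escape. The union of $L$ with the region corresponding to the outer half of this annulus is the range $U$.
\end{proof}

\section{Rays and dividing curves}

For a marked map $f$, there is a unique orientation preserving homeomorphism $k_f:\R/\Z\rightarrow\S^1$ which conjugates doubling to $B_f$. The \textit{ray} of angle $\theta$ is the image under $\psi_f$ of the radius of $\E$ ending at $k_f(\theta)$.

Let $g\in M_1$. Its ray of angle $0$ is forward invariant and lands at $\infty$. If $\theta\neq0$ has period $m$, then $k_g(\theta)$ is a repelling fixed point of $h^m$. Let $\tau$ be the local inverse of $h^m$ at this point, and let $\xi$ be a short path in $\E$ from a nearby point $\zeta$ to $\tau(\zeta)$. The curve $\xi\cup\tau(\xi)\cup\tau^2(\xi)\cup\dots$ tends to $k_g(\theta)$ non-tangentially. We call its image under $\psi_g$ a \textit{tail} of angle $\theta$. By Lindel\"of's Theorem, if the ray lands, then the tail lands at the same point.

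\begin{lemma}\label{tr}
Let $c\in M$, and assume that the critical orbit of $Q_c$ does not contain $\beta$. Let $f=\Phi^\lambda(c)$ be a marked map, and let $\rho$ be the hybrid conjugacy if $|\lambda|<1$, or the Petersen--Roesch conjugacy if $\lambda=1$.
\begin{enumerate}
\item The ray of angle $\theta$ of $Q_c$ lands at $z$ if and only if the ray of angle $\theta$ of $f$ lands at $\rho(z)$.
\item If $\lambda=1$, $\theta\neq0$ is periodic and $z$ is repelling, then $\rho(z)$ is repelling.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $\rho$ is an orientation preserving homeomorphism between neighbourhoods of $K_c$ and $K_f$. It induces an orientation preserving homeomorphism $k:\R/\Z\rightarrow\S^1$ between the circles of prime ends. By Lindel\"of's Theorem, the ray $\theta$ of $Q_c$ lands at $z$ if and only if $\psi_f$ has radial limit $\rho(z)$ at $k(\theta)$.

Let $\theta$ be dyadic, with landing point $z$. Then $\psi_f$ has radial limit $f(\rho(z))=\rho(Q_c(z))$ at $B_f(k(\theta))$. By the assumption on $c$, the ray $2\theta$ is the only one landing at $Q_c(z)$. Hence $B_f(k(\theta))=k(2\theta)$. Dyadic angles are dense, so $k=k_f$, which proves the first statement.

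In the second statement, a tail lands at $\rho(z)$, so by the Snail Lemma this point is repelling or parabolic. It differs from $\rho(\beta)=\infty$. If it were parabolic, its basin would lie in $K_f$. The cycle of $z$ would then attract an open set, which is impossible.
\end{proof}

The next lemma adapts the classical stability of periodic rays.

\begin{lemma}\label{st}
Let $g\in M_1$, and assume that a periodic ray of $g$, of angle $\theta\neq0$, lands at a repelling point $y$. For $f$ horocyclically close to $g$, the ray of angle $\theta$ of $f$ lands at the continuation $y_f$ of $y$.
\end{lemma}
\begin{proof}
Let $m$ be the period of $\theta$. The $2^m-2$ fixed points of $h^m$ in $\S^1\setminus\{1\}$ are repelling. By Lemma \ref{bl} they persist for $B_f^m$ in the same order, and they account for all its fixed points in $\S^1\setminus\{1\}$. Thus $k_f(\theta)$ is the continuation of $k_g(\theta)$. Let $\tau_f$ be the corresponding local inverse of $B_f^m$.

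Choose a disc $V$ around $y$ such that, for $f$ near $g$, the map $f^m$ is injective on $V$ and has an inverse branch $G_f$ mapping $V$ compactly into itself. Choose $\xi$ so that the whole tail lies in $V$. Let $\xi_f$ be a path from $\zeta$ to $\tau_f(\zeta)$ close to $\xi$. By Proposition \ref{comp} we have $\psi_f(\xi_f)\subset V$, and so $\psi_f(\tau_f(\zeta))=G_f(\psi_f(\zeta))$. By induction and uniqueness of lifts,
$$\psi_f(\tau_f^j(\xi_f))=G_f^j(\psi_f(\xi_f))\quad\mbox{for all }j\geq0.$$
Hence $\psi_f$ tends to $y_f$ along a curve ending at $k_f(\theta)$, and Lindel\"of's Theorem applies.
\end{proof}

\begin{prop}\label{wake}
Let $c\in M$, and assume that $Q_c$ has no parabolic cycle and that its critical orbit does not contain $\beta$. Let $c_n$ be centers such that $\Phi^{\lambda_n}(c_n)\rightarrow\Phi^1(c)$ horocyclically. Given a wake, for all large $n$ it contains $c_n$ if and only if it contains $c$.
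\end{prop}
\begin{proof}
Let $\theta_\pm$ be the angles of the wake. By Lemma \ref{tr}, the rays $\theta_\pm$ of $\Phi^1(c)$ land at repelling points, which coincide if and only if the rays $\theta_\pm$ of $Q_c$ land together. By Lemma \ref{st}, for large $n$ this happens if and only if the rays $\theta_\pm$ of $\Phi^{\lambda_n}(c_n)$ land together. We conclude by Lemma \ref{tr} applied to $c_n$, and by (Q1).
\end{proof}

\begin{prop}\label{cen}
If $c$ is a center, then $\Phi^\lambda(c)\rightarrow\Phi^1(c)$ as $r(\lambda)\rightarrow\infty$.
\end{prop}
\begin{proof}
By Proposition \ref{comp} it suffices to consider a sequence converging to some $g=\Phi^1(c')$. The critical point $-1$ is periodic for $g$, so $c'$ is a center. By Proposition \ref{wake}, $c$ and $c'$ lie in the same wakes. By (Q1) they are equal.
\end{proof}

The dividing arcs of \cite{L} separate the part of the dynamics which is to be straightened from the parabolic part. The following curves do the same for the set $L$, and they survive when the parabolic point is perturbed. We say that a closed curve \textit{divides} two points if it avoids them and has different winding numbers around them. This does not depend on the chart.

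\begin{lemma}\label{div}
Let $g$ and $L$ be as in Proposition \ref{ql}, and let $x\in L$ and $x'\in K_g\setminus L$. There are closed curves $\gamma_f$, depending continuously on $f=f_{\lambda,A}$ near $g$, such that $\gamma_g$ divides $x$ and $x'$, and such that for $f$ horocyclically close to $g$ the curve $\gamma_f$ meets $K_f$ only at one point of the Julia set.
\end{lemma}
\begin{proof}
By (Q3), a pair of rational rays separates $\rho^{-1}(x)$ from $\rho^{-1}(x')$. The image of its closure under $\rho$ is a Jordan curve $\gamma$ which divides $x$ and $x'$, and meets $K_g$ at a single point $y$. The two angles are not dyadic, since no two dyadic rays land together. By Lemma \ref{tr}, an iterate $g^l$ sends $y$ to a repelling periodic point, and we may assume that it makes both angles periodic. As the critical orbit is infinite, $g^l$ is locally invertible at $y$.

Pulling back two tails by this local inverse, we obtain two curves in $\Lambda_g$ which land at $y$ through the same prime ends as the two ends of $\gamma$. By Wolff's Lemma, each can be joined in $\Lambda_g$ to the corresponding end of $\gamma$ by an arc arbitrarily close to $y$. We replace the ends of $\gamma$ accordingly, and call $\gamma_g$ the result. The change takes place in a small disc around $y$, so $\gamma_g$ still divides $x$ and $x'$.

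In the notation of Lemma \ref{st}, a tail has the form $\bigcup_{j\geq0}G_g^j(\eta)$, where $\eta\subset\Lambda_g$ is a path from a point $z$ to $G_g(z)$. Let $\eta_f$ be $\eta$ followed by the segment from $G_g(z)$ to $G_f(z)$. To define $\gamma_f$, pull back $\bigcup_{j\geq0}G_f^j(\eta_f)$ by the local inverse of $f^l$, for each of the two tails, and attach the two curves by short segments to the unchanged part of $\gamma_g$. They land at the continuation of $y$, which belongs to the Julia set. The maps $G_f$ are uniform contractions, so $\gamma_f$ depends continuously on $f$. The unchanged part, the segments and the paths $\eta_f$ lie in a fixed compact subset of $\Lambda_g$. The statement follows from (\ref{usc}) and the complete invariance of $\Lambda_f$.
\end{proof}

\section{The Convergence Theorem}

\begin{teor}\label{thm}
As $r(\lambda)\rightarrow\infty$, the maps $\Phi^\lambda$ converge to $\Phi^1$ uniformly on $M$.
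\end{teor}

The function $\Phi^\lambda-\Phi^1$ is continuous on $M$ and holomorphic in its interior. By the Maximum Principle, it suffices to prove uniform convergence on $\partial M$. Assume that it fails. Approximating boundary points by centers, we find $\delta>0$, multipliers $\lambda_n\in\D$ with $r(\lambda_n)\rightarrow\infty$, and centers $c_n$ of period at least $n$ converging to a point of $\partial M$, such that
$$|\Phi^{\lambda_n}(c_n)-\Phi^1(c_n)|>\delta.$$
Let $\Gamma_n$ be the path of marked maps
$$\Phi^\lambda(c_n),\qquad\frac1{1-\lambda}=\frac1{1-\lambda_n}+t,\qquad0\leq t\leq t_n.$$
By Proposition \ref{cen}, we can choose $t_n$ so that the $\sigma$-coordinate of the final point is within $1/n$ of $\Phi^1(c_n)$. Along $\Gamma_n$ we have $r(\lambda)\geq r(\lambda_n)$. Every map of $\Gamma_n$ is hyperbolic, and
\begin{equation}\label{star}
\begin{array}{c}
\mbox{its only non-repelling cycle in $\C$ is that of the critical}\\
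\mbox{point $-1$, which has the same period as $c_n$.}
\end{array}
\end{equation}

By Proposition \ref{comp}, after passing to a subsequence, the sets $\sigma(\Gamma_n)$ converge in the Hausdorff topology to a continuum $X\subset M_1$ of diameter at least $\delta$. Then $Y=(\Phi^1)^{-1}(X)$ is a non-degenerate continuum in $M$ which meets $\partial M$. Every $g\in X$ is the horocyclic limit of maps $f_n\in\Gamma_n$.

Given such $g$ and $f_n$, and given $0<\epsilon<\delta/2$, we can follow $\Gamma_n$ from $f_n$, in a suitable direction, up to the first map $f'_n$ with $|\sigma(f'_n)-\sigma(g)|=\epsilon$. We call these subpaths \textit{$\epsilon$-paths at $g$}. Along a subsequence, $f'_n$ tends to a map $g'\in X$ with $|\sigma(g')-\sigma(g)|=\epsilon$. For small $\epsilon$ and large $n$, all the maps of an $\epsilon$-path are horocyclically close to $g$.

\begin{claim}\label{c1}
Let $W$ be a hyperbolic component of $M$. Then $Y\cap W=\varnothing$, and $Y\cap\partial W$ has empty interior in $Y$.
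\end{claim}
\begin{proof}
Let $m$ be the period of $W$. For $c\in W$, the map $\Phi^1(c)$ has an attracting cycle of period $m$ with the same multiplier as that of $Q_c$. This cycle persists under perturbation, so $c\notin Y$ by (\ref{star}).

Assume that $Y\cap\partial W$ has an interior point $c$ in $Y$. Since $Y$ has no isolated points, we may suppose that $c$ is not the root of $W$. By continuity, $g=\Phi^1(c)$ has a cycle of period $m$ in $\C$ whose multiplier equals that of $Q_c$, and hence lies in $\S^1\setminus\{1\}$. By the Fatou--Shishikura inequality it is the only non-repelling cycle of $g$ in $\C$. Let $\mu(f)$ be the multiplier of its continuation. On $\overline W$ near $c$, the function $\mu\circ\Phi^1$ is the multiplier map of $W$, which is injective.

Take $\epsilon$-paths at $g$, with $\epsilon$ so small that the points of $X$ within $\epsilon$ of $\sigma(g)$ belong to $\Phi^1(\partial W)$. Then $\mu(g)$ and $\mu(g')$ are distinct nearby points of $\S^1$. Let $\omega$ be a root of unity strictly between them, of order $q\geq2$. For large $n$ the $\epsilon$-path contains a map $f''_n$ with $\mu(f''_n)=u_n\omega$ and $u_n>0$. By (\ref{star}) we have $u_n>1$. Along a subsequence $f''_n$ tends to some $g''\in X$, and $\mu(g'')=\omega$.

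Only the critical point $-1$ can be attracted by this parabolic cycle of $g''$. So each point of the cycle is a fixed point of $(g'')^{mq}$ of multiplicity $q+1$. For $(f''_n)^{mq}$ it splits into a fixed point of multiplier $u_n^q$, and $q$ fixed points which are cyclically permuted by $(f''_n)^m$ and have a common multiplier $\nu_n$. The sum of the indices
$$\frac1{1-u_n^q}+\frac q{1-\nu_n}$$
has a finite limit. Hence $1-\nu_n\sim q(u_n^q-1)$, and $|\nu_n|<1$ for large $n$. This contradicts (\ref{star}).
\end{proof}

\begin{claim}\label{c2}
The set $Y\cap\partial M$ contains an infinitely renormalizable parameter.
\end{claim}
\begin{proof}
Let $Y_0$ be the set of $c\in Y$ for which all cycles in $\C$ are repelling and the critical orbit does not contain $\beta$. By Claim \ref{c1}, the set $Y\setminus Y_0$ is covered by countably many points and countably many sets $Y\cap\partial W$, all closed and nowhere dense in $Y$. By Baire's Theorem, $Y_0$ is dense in $Y$, so it has more than one point. By Proposition \ref{wake}, all its points lie in the same wakes. By (Q2), they are infinitely renormalizable.

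If such a point lies in a component of the interior of $M$, then $Y$ meets the boundary of this component, because $Y$ is connected and meets $\partial M$. By (Q2), this boundary consists of infinitely renormalizable parameters.
\end{proof}

Let $c$ be the parameter given by Claim \ref{c2}, and set $g=\Phi^1(c)$. By invariance of domain, $g\in\partial M_1$. Since $K_g$ has empty interior, $g\neq f_{1,0}$, so $A$ is a local coordinate on $Per_1(1)$ at $g$. Let $F:U'\rightarrow U$ and $L$ be as in Proposition \ref{ql}. For $f=f_{\lambda,A}$ in a neighbourhood of $g$ in $\C^2$, the iterate $f^p$ restricts to a quadratic-like map $F_f:U'_f\rightarrow U$ with critical value $v_f=F_f(-1)$. Let $T_f$, $\varphi_f$ and $\chi$ be given by Straightening in Families.

The maps of $\Gamma_n$ all have the same internal class. However, $F_f$ may have disconnected Julia set, and then $\chi(f)$ is not a hybrid invariant. The next two claims show that it varies very little. The corresponding difficulty inside a single parameter plane is the shrinking of decorations, treated in \cite{D} and \cite{PR2}.

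When $\chi(f)\notin M$, let $\kappa(f)$ be the least $k\geq0$ with $F_f^k(v_f)\notin U'_f$.

\begin{claim}\label{c3}
There is an integer $j\geq1$ with the following property. For small $\epsilon$ and large $n$, if $\chi\notin M$ along an $\epsilon$-path at $g$, then any two values of $\kappa$ on this path differ by less than $j$.
\end{claim}
\begin{proof}
Fix an open set $U''$ with $L\subset U''\subset\subset U'$. We apply Lemma \ref{div} to the pairs in the compact set $L\times(K_g\setminus U'')$. This gives finitely many families $\gamma^i_f$, open sets $V\supset L$ and $V'\supset K_g\setminus U''$, and a number $d>0$, such that any pair in $V\times V'$ is divided by some $\gamma^i_g$ which stays at spherical distance at least $d$ from both points. We compute winding numbers in a chart whose point at infinity lies in $\Lambda_g$ and on none of these curves.

Choose $j$ so that $F^{-j}(U)\subset\subset V$. For $f$ horocyclically close to $g$, each $\gamma^i_f$ is uniformly close to $\gamma^i_g$, and by (\ref{usc})
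$$F_f^{-j}(U)\subset V,\qquad K_f\setminus U'_f\subset V'.$$

Suppose that two maps $f_1$ and $f_2$ of the $\epsilon$-path satisfy $\kappa(f_2)=k$ and $\kappa(f_1)\geq k+j$. Set $x(f)=f^{pk}(v_f)$. Then $x(f_1)\in V$ and $x(f_2)\in V'$. Hence, for some $i$, the winding number of $\gamma^i_f$ around $x(f)$ takes different values at $f_1$ and $f_2$. On the other hand, by (\ref{star}) the point $x(f)$ belongs to a superattracting cycle in $K_f$, so it never lies on $\gamma^i_f$. Both move continuously along the path, so the winding number is constant. This is a contradiction.
\end{proof}

\begin{claim}\label{c4}
For all small $\epsilon$, the limit $g'$ of the endpoints of the $\epsilon$-paths at $g$ satisfies $\chi(g')=\chi(g)$.
\end{claim}
\begin{proof}
The set of maps of an $\epsilon$-path for which $\chi\in M$ is closed. It is also open, because for such a map the critical orbit of $F_f$ is a cycle in $U'_f$, which by (\ref{star}) moves continuously along the path. If this set is the whole path, then $\chi$ is continuous on it and takes its values among the centers, so $\chi(f'_n)=\chi(f_n)$. If this happens for infinitely many $n$, the claim follows from the continuity of $\chi$. We may thus assume that $\chi\notin M$ along all the paths.

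Let $j$ be as in Claim \ref{c3}. For $f$ near $g$, the critical point does not escape during the first $j+2$ iterations. So the relation $T_f\circ F_f=T_f^2$ extends $T_f$ to a homeomorphism from $\mathcal A_f=\overline U\setminus F_f^{-j}(U)$ onto a fixed closed round annulus in $\C\setminus\overline\D$. The extension is jointly continuous, and it equals $b_{\chi(f)}\circ\varphi_f$.

Since $\Lambda_g$ is connected and dense, it contains a path joining the two boundary curves of $\mathcal A_g$. Hence the compact set $T_g(K_g\cap\mathcal A_g)$ does not separate $0$ from $\infty$. It therefore has a neighbourhood $O$ which carries a continuous branch of the logarithm, with values in a compact subset $Z$ of the right half-plane. By (\ref{usc}),
$$T_f(K_f\cap\mathcal A_f)\subset O$$
for $f$ horocyclically close to $g$.

Let $k$ be the minimum of $\kappa$ on the $\epsilon$-path, and set $\zeta(f)=b_{\chi(f)}(\chi(f))$. By Claim \ref{c3}, we have $F_f^k(v_f)\in K_f\cap\mathcal A_f$ along the whole path, so that
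$$\zeta(f)^{2^k}=T_f(F_f^k(v_f))\in O.$$
Thus a continuous branch of $\log\zeta$ along the path takes its values in $2^{-k}(Z+2\pi iN)$, for a single integer $N$. This set has the same hyperbolic diameter as $Z$ in the right half-plane. It follows that the hyperbolic distance in $\C\setminus M$ between $\chi(f_n)$ and $\chi(f'_n)$ is bounded independently of $n$.

Now $\chi(f_n)$ tends to $\chi(g)$, which belongs to $M$ because $L$ is connected. Hyperbolic balls of bounded radius in $\C\setminus M$ shrink to a point when their centers approach $M$. Hence $\chi(f'_n)$ tends to $\chi(g)$ as well, that is $\chi(g')=\chi(g)$.
\end{proof}

Letting $\epsilon$ tend to $0$, we see that $g$ is not an isolated point of the analytic set $\chi^{-1}(\chi(g))\cap\{\lambda=1\}$. This set therefore contains a neighbourhood of $g$ in $Per_1(1)$. For every map $f$ in that neighbourhood, the orbit of $-1$ under $f^p$ stays in $U$, so $f\in M_1$. This contradicts $g\in\partial M_1$, and proves Theorem \ref{thm}.\hfill$\Box$

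\subsection{Sharpness}

\begin{prop}\label{sharp}
If $\lambda_n\in\D$ tends to $1$, but not horocyclically, then $M_{\lambda_n}$ does not converge to $M_1$.
\end{prop}
\begin{proof}
Along a subsequence, $r(\lambda_n)$ tends to some $r_0\in[1/2,\infty)$. Set $s_n=1/(1-\lambda_n)$, so that $|\Im s_n|\rightarrow\infty$, and define $\mu_n$ by
$$\frac1{1-\mu_n}=\frac12-i\Im s_n.$$
Then $|\mu_n|=1$ and $\mu_n\rightarrow1$. By (\ref{card}), the set $M_{\lambda_n}$ contains the point
$$\mu_n\Big(1+\frac1{r(\lambda_n)-\frac12}\Big),$$
which tends either to $\infty$ or to a real number $\sigma>1$. Since $M_1$ is compact, it remains to check that such a $\sigma$ is not in $M_1$. By (\ref{sigma}) it corresponds to a purely imaginary $A\neq0$. The reflection $z\mapsto-\overline z$ then commutes with $f_{1,A}$ and exchanges the critical points, so both lie in the basin of $\infty$.
\end{proof}

\subsection{Isotopy}

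\begin{prop}\label{iso}
There is an isotopy $H_t:\C\rightarrow\C$, $0\leq t\leq1$, with $H_0(c)=4c$ and $H_t=\Phi^t$ on $M$.
\end{prop}
\begin{proof}
By Theorem \ref{thm}, the map $(t,c)\mapsto\Phi^t(c)$ is continuous on $[0,1]\times M$, and each $\Phi^t$ is injective. Hence $\Phi^t\circ(\Phi^0)^{-1}$ is an isotopy of the continuum $M_0$ which starts at the identity. Oversteegen and Tymchatyn \cite{OT} proved that every isotopy of a plane continuum starting at the identity extends to an isotopy of the plane starting at the identity.
\end{proof}

\end{document}
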